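\documentclass[12pt]{article}
\usepackage{amssymb,amsfonts,amsthm,amsmath}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newtheorem{Theorem}{Theorem}
\newtheorem{Note}{Note}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\DeclareMathOperator{\alt}{alt}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\res}{res}

\begin{document}
\title{Odd cohomology of compactified Jacobians for unibranch plane curve singularities}
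\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct rational curves with a single unibranch planar singularity whose compactified Jacobians have nonzero cohomology in odd degree. This disproves the vanishing conjecture of van Straten and Warmt. It also shows that the affine Springer fiber of a totally ramified elliptic element of $\gl_n$ can be impure.

The singularities have two Puiseux pairs. We show that their Betti numbers grow faster than their Euler characteristics, by evaluating equivariant homology classes on a large family of self-linked subschemes of the plane.
\end{abstract}

\section{Introduction}
This paper concerns the topology of the compactified Jacobian $\overline{J}C$, the moduli space of rank one torsion free sheaves of degree zero on an integral complex projective curve $C$. We take $C$ to be rational, with one singular point, which is planar and unibranch. Then $\overline{J}C$ depends up to homeomorphism only on the singularity. It is a connected component of the affine Springer fiber of a totally ramified elliptic element of $\gl_n$, see \cite{Bea,KL,Lau} and Section 2.

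Van Straten and Warmt conjectured that the odd cohomology of $\overline{J}C$ vanishes, see \cite{Pio}. A closely related conjecture of Goresky, Kottwitz and MacPherson \cite{GKM1} says that affine Springer fibers have pure cohomology. Its translation to compactified Jacobians is due to Laumon \cite{Lau}.

Both statements hold when $\overline{J}C$ is paved by affine spaces. Pavings are known for one Puiseux pair \cite{LS,GKM2,Pio}, for the characteristic exponents $(4,2q,s)$, $(6,8,s)$ and $(6,10,s)$ \cite{Pio}, and for the exponents $(ap,aq,aq+1)$ \cite{GMO}. For an arbitrary branch, Kivinen and Tsai computed the weight polynomial and found that only even weights appear in it \cite{KT}.

We consider the branches
\begin{equation}\label{branch}
t=s^{2a},\qquad \gamma=s^{a(2d+1)}+s^{a(2d+1+e)+1},\qquad d,e\geq 0,
\end{equation}
of multiplicity $n=2a$. We write $J_{d,e}$ for the compactified Jacobian and $\beta(J_{d,e})$ for the sum of its Betti numbers. Let $a=2k(k+1)$ with $k\geq 7$. Theorem \ref{main} gives constants $c>0$ and $C_0$ such that for all $m\geq 1$
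\begin{equation}\label{growth}
\max_{m\leq e\leq m+C_0}\beta(J_{m,e})\ \geq\ c\,m^{\,n+k(k-7)/2}.
\end{equation}
On the other hand, a theorem of Fantechi, G\"ottsche and van Straten \cite{FGS} implies that in the same range
$$
\chi(J_{m,e})=O(m^{n-1}).
$$
So odd cohomology must occur for large $m$. The resulting varieties are impure and have no affine paving. Our smallest multiplicity is $n=224$, and we do not compute how large $m$ has to be.

The preprint \cite{Ch1} announces purity for all anisotropic affine Springer fibers of $GL_n$. Corollary \ref{impure} is incompatible with that statement. We have not tried to locate the source of the discrepancy.

The link between affine Springer fibers and the Hilbert scheme of points in the plane comes from the work of Kivinen \cite{Kiv} and of Gorsky, Kivinen and Oblomkov \cite{GKO}, which builds on \cite{BFM,BFN}. In \cite{GKO}, multiplying $\gamma$ by $t$ corresponds to twisting by $\cO(1)$ on $\Hilb^n$. Here we use one Hilbert scheme for each Puiseux pair. In Section 4, we produce homology classes from pairs of sections on $\Hilb^n$ and $\Hilb^a$, and we bound the poles of all classes. In Section 5, we relate these classes to the Betti numbers of a single curve. In Section 6, we evaluate them on pairs of punctual schemes which are limits of $a$ points and of $a$ tangent vectors at these points. There is a family of such pairs of dimension greater than $n-1$, and this gives (\ref{growth}).

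\section{Affine Springer Fibers and Hilbert Schemes}
\subsection{}
Let $F=\C((t))$ and $\cO=\C[[t]]$. Let $\Gr$ be the ind-variety of $\cO$-lattices in $F^n$, and let $\Gr^0$ be the component containing $\cO^n$. The lattices with $t^N\cO^n\subset L\subset t^{-N}\cO^n$ form a projective variety $\Gr_N$, which is paved by Schubert cells.

\begin{Definition}
The affine Springer fiber of $\gamma\in\gl_n(F)$ is
$$
\Sp_\gamma=\{L\in\Gr:\ \gamma L\subset L\}.
$$
\end{Definition}

A branch $t=s^n$, $\gamma=\gamma(s)$ defines an operator $\gamma$ on $\C((s))\cong F^n$. Let $C$ be a rational projective curve with this branch as its only singularity. Then $\overline{J}C$ is homeomorphic to $\Sp_\gamma\cap\Gr^0$, see \cite{Bea,Lau}.

\begin{Theorem}(\cite{FGS})\label{fgs}
The Euler characteristic $\chi(\overline{J}C)$ is the length of the zero-dimensional scheme $M_{0,0}(C,[C])$, which parameterizes the deformations of the normalization map $\mathbb{P}^1\to C$ with fixed target.
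\end{Theorem}

\subsection{}
For a torus $S$ acting on a variety $X$, we write $H^S_*(X)$ for equivariant Borel--Moore homology with complex coefficients. In each degree it is the Borel--Moore homology of a bundle with fiber $X$ over a product of projective spaces. We call such a bundle an approximation of $X$.

\begin{Lemma}\label{weights}
Let $S$ be a torus of diagonal matrices and $V$ a finite-dimensional representation of $S$. Let $X\subset\Gr_N\times V$ be closed and $S$-stable, and let $X'\to X$ be a proper surjective $S$-morphism. Then $H^S_*(X')$ and $H^S_*(X)$ have the same image in $H^S_*(\Gr_N\times V)$.
\end{Lemma}
\begin{proof}
Pass to approximations and use mixed Hodge theory \cite{Del}. The $i$th Borel--Moore homology of a variety has weights $\geq -i$, and a proper surjection is surjective on $W_{-i}$. For $\Gr_N\times V$ this group is pure of weight $-i$. By strictness, each of the two images is the image of $W_{-i}$.
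\end{proof}

\subsection{}
Let $\bT\subset GL_n(\C)$ be the diagonal torus, with weights $z_1,\dots,z_n$. We denote the class of the fixed lattice $t^\mu\cO^n$ by $w^\mu$. The $\C[z]$-module $H^{\bT}_*(\Gr)=\bigcup_N H^{\bT}_*(\Gr_N)$ is free on the Schubert classes, and localization gives
$$
H^{\bT}_*(\Gr)\subset \C(z_1,\dots,z_n)[w_1^{\pm1},\dots,w_n^{\pm 1}].
$$
Permutation matrices permute the pairs $(w_i,z_i)$, and $t^\mu$ acts as multiplication by $w^\mu$.

Let $\mathcal{C}$ be the variety of pairs $(z,\varphi)$, where $z\in\C^n$ and $\varphi$ is a polynomial of degree less than $n$ with all $\varphi(z_i)\neq 0$. We put $w_i=\varphi(z_i)$. The next lemma is the easy part of a theorem in \cite{BFM}.

\begin{Lemma}\label{bfm}
Every element of $H^{\bT}_*(\Gr)$ is a regular function on $\mathcal{C}$.
\end{Lemma}
\begin{proof}
By the Bott--Samelson construction, the Schubert classes are obtained from $1$ by applying permutations, the matrices $t^\mu$, and the divided differences $(1-s_i)/(z_i-z_{i+1})$. Each of these preserves $\C[\mathcal{C}]$.
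\end{proof}

\subsection{}
Let $\Hilb^b$ be the Hilbert scheme of $b$ points in the plane with coordinates $x,y$. For a $b$-tuple $D$ of monomials, put
$$
\Delta_D=\det\big(D_i(x_j,y_j)\big)_{i,j=1}^b .
$$
We write $\Delta$ for the Vandermonde determinant, which corresponds to $(1,y,\dots,y^{b-1})$. If $D_0$ is a basis of $\C[x,y]/I$, then $\Delta_D/\Delta_{D_0}$ is a regular function near $I\in\Hilb^b$, namely the determinant of $D$ in the basis $D_0$. These Pl\"ucker ratios include local coordinates at $I$. We define
$$
A_b=\mathrm{span}_{\C}\{\Delta_D/\Delta\}.
$$
Let $\sym$ and $\alt$ be the symmetrizer and the antisymmetrizer of $S_b$. We need the following form of Haiman's $n!$ theorem. It says that multiplication followed by $\alt$ is a perfect pairing on the Procesi bundle, with values in $\cO(1)$.

\begin{Theorem}(\cite{Hai}, Section 3)\label{haiman}
Let $D_0$ be a basis of $\C[x,y]/I$. There are polynomials $g_1,\dots,g_{b!}$ in $x_1,y_1,\dots,x_b,y_b$ such that the matrix of regular functions $\alt(g_ig_j)/\Delta_{D_0}$ is invertible at $I$.
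\end{Theorem}

\section{Betti Numbers of $J_{d,e}$}
\subsection{}
From now on we fix $k\geq 7$ and put
$$
a=2k(k+1),\qquad n=2a,\qquad \kappa=n+\frac{k(k-7)}{2}.
$$
Let $E=\C((\varpi))$ with $\varpi^2=t$, and let $\cO_E=\C[[\varpi]]$. We identify $E^a$ with $F^n$ using the basis $e_1,\varpi e_1,\dots,e_a,\varpi e_a$. Define $\pi\in\gl_a(E)$ by $\pi e_j=e_{j-1}$ for $j>1$ and $\pi e_1=\varpi e_a$. Then $\pi^a=\varpi$, and the compactified Jacobian for the branch (\ref{branch}) is
$$
J_{d,e}=\Sp_\gamma\cap\Gr^0,\qquad \gamma=\varpi^{2d+1}(1+\varpi^e\pi).
$$

\begin{Theorem}\label{main}
There are constants $c>0$ and $C_0$, depending only on $k$, such that for all $m\geq 1$
$$
\max_{m\leq e\leq m+C_0}\beta(J_{m,e})\geq c\,m^{\kappa}.
$$
\end{Theorem}

The proof occupies Sections 4--6. We first derive the consequences.

\subsection{}
\begin{Proposition}\label{euler}
Let $\ell=a(2d+1+e)+1$. Then $\chi(J_{d,e})\leq (n\ell)^{n-1}$.
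\end{Proposition}
\begin{proof}
Put $Y(u)=u^{a(2d+1)}+u^\ell$, so that $\C(u^n,Y(u))=\C(u)$. The branch has the polynomial equation $\Phi(t,\gamma)=\prod_{u^n=t}(\gamma-Y(u))=0$. Set
$$
t(s)=s^n+c_2s^{n-2}+\dots+c_n,\qquad u(s)=s\,(1+c_2s^{-2}+\dots+c_ns^{-n})^{1/n}.
$$
The coefficient $h_j(c)$ of $s^{-j}$ in $Y(u(s))$ is a polynomial in $c_2,\dots,c_n$ of degree at most $\ell+j$. Let $Z\subset\C^{n-1}$ be the scheme defined by $h_1,\dots,h_{(n-1)\ell}$.

We claim that $Z$ is supported at the origin. At a point of $Z$, let $Y_+$ be the polynomial part of $Y(u(s))$. The polynomial
$$
\Phi(t(s),Y_+)=\prod_{\omega^n=1}\big(Y_+-Y(\omega u(s))\big)
$$
is $O(s^{-1})$ at infinity, so it vanishes. Hence $Y_+=Y(\omega u(s))$ for some $\omega$, and $u(s)\in\C(s)$. Since $u(s)^n=t(s)$, we get $u(s)=s$, which proves the claim. B\'ezout's theorem for $n-1$ general linear combinations of the $h_j$ now bounds the length of $Z$ by $(n\ell)^{n-1}$.

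Consider a deformation of $\mathbb{P}^1\to C$ over an Artin local ring $R$. The normalization is an isomorphism away from the singular point, so the deformation is determined by its completion at that point. There is a unique coordinate $s$ on the completion, lifting the given one, in which $t=t(s)$ with nilpotent $c_i\in R$. Indeed, $\C[[s]]$ is the direct sum of $s^{n-1}\C[[s]]$ and the span of $1,\dots,s^{n-2}$, and one argues by induction on the length of $R$.

In $R((s))$, all but one of the factors of $\Phi(t,\gamma)$ are units. So $\gamma=Y(u(s))$, and the deformation is determined by the $c_i$. As $\gamma\in R[[s]]$, all $h_j(c)$ vanish. Thus $M_{0,0}(C,[C])$ is a subscheme of $Z$, and Theorem \ref{fgs} applies.
\end{proof}

\subsection{}
\begin{Corollary}\label{odd}
For every sufficiently large $m$, there is an $e$ with $m\leq e\leq m+C_0$ such that $J_{m,e}$ has nonzero cohomology in odd degree.
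\end{Corollary}
\begin{proof}
The odd Betti numbers add up to $(\beta-\chi)/2$. For the $e$ given by Theorem \ref{main}, we have $\beta\geq c\,m^n$, while $\chi=O(m^{n-1})$ by Proposition \ref{euler}.
\end{proof}

\begin{Corollary}\label{impure}
The varieties in Corollary \ref{odd} have no paving by affine spaces, and their cohomology is not pure.
\end{Corollary}
\begin{proof}
A paved projective variety has no odd cohomology. By \cite{KT}, the weight polynomial $\sum_{i,j}(-1)^i\dim\mathrm{gr}^W_jH^i(J_{d,e})\,z^j$ is a polynomial in $z^2$. If each $H^i$ were pure of weight $i$, the odd Betti numbers would therefore vanish.
\end{proof}

\section{Homology Classes in Families}
\subsection{}
Let $T\subset\bT$ be the diagonal torus of $GL_a(\C)\subset GL_a(E)$. Its weights are $y_j=z_{2j-1}=z_{2j}$, and $H^T_*(\Gr)=H^{\bT}_*(\Gr)\otimes_{\C[z]}\C[y]$. By Lemma \ref{bfm}, we can restrict classes to the subvariety $\mathcal{C}'\subset\mathcal{C}$ where $z_{2j-1}=z_{2j}$ for all $j$. This gives a $\C[y]$-linear map
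$$
\res: H^T_*(\Gr)\to\C[\mathcal{C}']\subset K:=\C(x_j,y_j,v_j:\ 1\leq j\leq a),
$$
where $x_j=\varphi(y_j)$ and $v_j=\varphi'(y_j)$. A point of $\mathcal{C}'$ defines the subscheme of length $n$ with ideal
\begin{equation}\label{doubled}
\Big(x-\varphi(y),\ \prod_{j}(y-y_j)^2\Big).
\end{equation}
For distinct $y_j$, it consists of the points $(x_j,y_j)$ with the tangent directions $(v_j,1)$. We regard $A_n$ as a space of regular functions on $\mathcal{C}$, written in the variables $(w_i,z_i)$. Its restriction $\res(A_n)$ is obtained by evaluating at (\ref{doubled}).

The map $\res$ commutes with $S_a$. Multiplication of $e_j$ by $\varpi$ is the transposition $s_{2j-1}$ followed by multiplication by $w_{2j-1}$. This transposition acts trivially on $\mathcal{C}'$, so the operator becomes multiplication by $x_j$ in $K$.

\subsection{}
Let $S$ be $\bT$ or $T$, and let $V\subset\gl_n(F)$ be a bounded, closed, $S$-stable affine subspace. Put
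$$
Y_N(V)=\{(L,\gamma)\in\Gr_N\times V:\ \gamma L\subset L\}.
$$
The condition depends only on $\gamma$ modulo a high power of $t$. We always replace $V$ by such a finite-dimensional quotient. By homotopy invariance, the choice of the quotient has no effect.

\begin{Definition}
Let $N(V)\subset H^S_*(\Gr)$ be the union over $N$ of the images of
$$
H^S_*(Y_N(V))\to H^S_*(\Gr_N\times V)\cong H^S_*(\Gr_N),
$$
where the isomorphism is inverse to flat pullback.
\end{Definition}

This is a module over $H^*_S(\mathrm{pt})$ with the following properties.
\begin{enumerate}
\item[(a)] If $V'\subset V$, then $N(V)\subset N(V')$, by Gysin pullback.
\item[(b)] If $V'\subset V$ is a hyperplane with normal weight $\alpha$, then $\alpha N(V')\subset N(V)$. These are the classes pushed forward from the subvarieties $Y_N(V')$.
\item[(c)] If a monomial matrix $g$ normalizes $S$, then $gN(V)=N(gVg^{-1})$.
\item[(d)] Let $V$ be stable under a connected reductive group $G'\subset GL_n(\C)$ with maximal torus $S$. Then $N(V)$ is generated by classes invariant under the Weyl group of $G'$. This follows from $H^S_*(Y)=H_S^*(\mathrm{pt})\otimes_{H^*_{G'}(\mathrm{pt})}H^{G'}_*(Y)$.
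\item[(e)] Restriction from $\bT$ to $T$ maps $N(V)$ to $N(V)$.
\end{enumerate}

\subsection{}
We treat two situations together. In the first,
$$
b=n,\qquad \varepsilon=t,\qquad S=\bT,\qquad \psi(\xi)=\xi.
$$
In the second,
$$
b=a,\qquad \varepsilon=\varpi,\qquad S=T,\qquad \psi(\xi)=\varpi^{2d+1}(1+\xi).
$$
Let $\fg=\gl_b(\C[[\varepsilon]])$, and let $\fn\subset\fg$ consist of the matrices which are strictly upper triangular modulo $\varepsilon$. The space $\fn/\fn^2$ has coordinates $c_0,\dots,c_{b-1}$. Here $c_i$ is the constant term of the entry $(i,i+1)$ for $i>0$, and $c_0$ is the coefficient of $\varepsilon$ in the entry $(b,1)$. Let $\fn_i\subset\fn$ be the hyperplane $c_i=0$, with normal weight $\alpha_i$. Put
$$
N_e=N(\psi(\varepsilon^e\fn)),\qquad N_{e,i}=N(\psi(\varepsilon^e\fn_i)).
$$
Let $\widetilde W=S_b\ltimes\mathbb{Z}^b$ be the group of monomial matrices whose nonzero entries are powers of $\varepsilon$. It is generated by $s_1,\dots,s_{b-1}$ and a cyclic shift, which preserves $\fn$ and permutes the $\fn_i$ cyclically.

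\begin{Lemma}\label{ops}
In both situations the following statements hold.
\begin{enumerate}
\item $N_e$ is stable under $\widetilde W$.
\item $\alpha_iN_{e,i}\subset H^{>0}_S(\mathrm{pt})N_e+\sum_{g\in\widetilde W}(1-g)N_e$ for all $i$.
\item If $f\in N_e$, then $\alt(f)/\Delta\in N(\psi(\varepsilon^{e+1}\fg))\subset N_{e+1}$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $i>0$. The space $\fn_i$ is stable under the Levi subgroup of $GL_b(\C)$ with roots $\pm\alpha_i$. By (d), the module $N_{e,i}$ is generated by $s_i$-invariant classes, so $(1-s_i)N_{e,i}\subset\alpha_iN_{e,i}$. By (a) and (b), we get $(1-s_i)N_e\subset N_e$. The cyclic shift preserves $N_e$ by (c). This proves 1.

If $f\in N_{e,i}$ is $s_i$-invariant, then $\alpha_if$ lies in $N_e$ and equals $\frac12(1-s_i)\alpha_if$. This proves 2 for $i>0$, and the cyclic shift gives the case $i=0$.

Finally, $\varepsilon^e\fn\supset\varepsilon^{e+1}\fg\supset\varepsilon^{e+1}\fn$, and the middle space is stable under $GL_b(\C)$. So 3 follows from (a) and (d).
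\end{proof}

In the second situation, we define
$$
\cN_{d,e}=\res(N_e)\subset K.
$$
By Lemma \ref{ops}, this is an $S_a$-stable module over $\C[x_j^{\pm1},y_j]$, and
\begin{equation}\label{raise}
\alt(\cN_{d,e})/\Delta\subset\cN_{d,e+1}.
\end{equation}

\begin{Proposition}\label{lower}
The invariant part $\cN_{d,e}^{S_a}$ contains $\res(A_n)^d\,A_a^{\,e}$.
\end{Proposition}
\begin{proof}
In the first situation, $1\in N(\fg)$, because $\fg$ preserves $\cO^n$. Take a symmetric class in $N(t^j\fg)\subset N_j$, multiply it by a monomial in $w$ and $z$, and apply part 3 of Lemma \ref{ops}. This multiplies the class by a scalar multiple of $\Delta_D/\Delta$, with $D$ arbitrary. By induction, $A_n^d\subset N(t^d\gl_n(\cO))$.

In the second situation, $\psi(\fn)\subset t^d\gl_n(\cO)$. So $\res(A_n)^d\subset\cN_{d,0}$ by (a) and (e). The same induction, now using (\ref{raise}), finishes the proof.
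\end{proof}

\subsection{}
We now show that the poles of arbitrary classes exceed those in Proposition \ref{lower} by a bounded amount.

\begin{Proposition}\label{upper}
If $f\in\cN_{d,e}$, then $\Delta^{4(d+1)+e+2}f$ belongs to $\C[x_j^{\pm1},y_j,v_j]$ and has degree at most $d+1$ in each $v_j$.
\end{Proposition}
\begin{proof}
Choose $l$ with $2l\in\{e+1,e+2\}$, and a diagonal matrix $h\in\gl_a(\C)$ with distinct entries. The $T$-fixed element $\gamma'=\varpi^{2d+1}(1+t^lh)$ lies in $\psi(\varpi^e\fn)$. By (a), we have $f=\res(\theta)$ for a class $\theta\in H^T_*(\Gr_N)$ which comes from $\Sp_{\gamma'}\cap\Gr_N$.

For $s\in\C$, let the matrix
$$
\eta_s=\begin{pmatrix}t&s\\ st&-t\end{pmatrix},\qquad \eta_s^2=t(s^2+t),
$$
act on each plane $Ee_j=F^2$, and put $\gamma_s=t^d\eta_s(1+t^lh)$. For $s\neq 0$, the matrix $\eta_s$ is a unit of $\cO$ times a $GL_2(\cO)$-conjugate of $\varpi$. The connected group $GL_2(\cO)$ commutes with $T$ and preserves $\Gr_N$, so it fixes $\theta$. Hence $\theta$ comes from $X_s=\Sp_{\gamma_s}\cap\Gr_N$ for every $s\neq 0$. In the compact approximation of $\Gr_N$, the approximation of $X_0$ is a deformation retract of a neighborhood. This neighborhood contains the approximation of $X_s$ for small $s$. So $\theta$ comes from $X_0$.

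The matrix $\gamma_0$ is diagonal, with entries $\pm t^{d+1}(1+t^lh_j)$. Thus $X_0$ is $\bT$-stable. Let $X'\to X_0$ be a projective $\bT$-equivariant resolution of its components. The map $H^{\bT}_*(X')\to H^T_*(X')$ is surjective, since $X'$ is smooth and projective. By Lemma \ref{weights}, $\theta$ is the restriction of a class $\widetilde\theta\in H^{\bT}_*(\Gr)$ which comes from $X_0$.

Let $m_{ij}$ be the valuation of the difference of the $i$th and $j$th entries of $\gamma_0$. We claim that
\begin{equation}\label{poles}
\Theta:=\widetilde\theta\,\prod_{i<j}(z_i-z_j)^{m_{ij}}\in\C[w^{\pm1},z].
\end{equation}
Poles can occur only along the hyperplanes $z_i=z_j$. Let $S'\subset\bT$ be the kernel of this root. By the localization theorem, after localizing at the prime $(z_i-z_j)$ we may replace $X_0$ by $X_0^{S'}$. The latter is a disjoint union of subvarieties of a split affine Springer fiber for $GL_2$, which has dimension $m_{ij}$ \cite{KL}. Its equivariant homology is generated by $\bT/S'$-equivariant classes of degree at most $2m_{ij}$. The fixed point coefficients of such a class of degree $2r$ are constant multiples of $(z_i-z_j)^{-r}$, and classes of odd degree localize to zero. This proves (\ref{poles}).

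Now $m_{2j-1,2j}=d+1$, and the four valuations between two different planes add up to $4(d+1)+2l$. Near a general point of $\mathcal{C}'$, use the coordinates on $\mathcal{C}$ given by
$$
(w_{2j-1},z_{2j-1})=(x_j,y_j),\qquad (w_{2j},z_{2j})=(x_j+u_jv_j,\ y_j+u_j).
$$
Then $\pm\Delta^{4(d+1)+2l}f$ is the coefficient of $\prod_ju_j^{d+1}$ in the Taylor expansion of $\Theta$. This coefficient has the required form.
\end{proof}

\section{Coinvariants and Betti Numbers}
\subsection{}
In this section $\fn\subset\gl_a(\cO_E)$. Let $B=\pi+\fn^2$. For $\pi'\in B$, put
$$
\xi=\varpi^e\pi',\qquad \gamma=\varpi^{2d+1}(1+\xi).
$$
Every $\pi'\in B$ maps $\Lambda_j=\pi^j\cO_E^a$ onto $\Lambda_{j+1}$. So $\cO_E[\pi']$ is the ring of integers of a totally ramified extension of $E$ of degree $a$, and the $\Lambda_j$ are the only lattices it preserves.

The valuation of the discriminant of $\gamma$ does not depend on $\pi'$. Hence $\cO[\gamma]\supset t^M\cO_E[\pi']$ with $M$ independent of $\pi'$, and every $\gamma$-stable lattice lies between $t^M\Lambda_j$ and $\Lambda_j$ for some $j$. The families below are therefore of finite type on each component of the ambient flag variety, and we may again replace $B$ by a finite-dimensional affine space.

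Call a family $p:X\to B$ \emph{good} if, on each such component, all the sheaves $R^ip_!\C$ are locally constant. A family with a finite stratification by good families is good. A fiber bundle with connected structure group over a good family is good, by the Leray spectral sequence.

\begin{Proposition}\label{const}
The family $Y_B\to B$ with fibers $\Sp_\gamma\cap\Gr^0$ is good. In particular, the Borel--Moore homology of $Y_B$ has total dimension $\beta(J_{d,e})$.
\end{Proposition}

A general statement of this kind is announced in \cite{Ch2}. We give an independent proof for our family. It uses the descent along Moy--Prasad filtrations which appears in the work of Waldspurger, DeBacker and Tsai \cite{Wal,DeB,Tsa}.

\subsection{}
Let $(b,\varepsilon,\zeta,r)$ be either $(n,t,\gamma,d+\frac12)$ or $(a,\varpi,\xi,e+\frac1a)$, and let $G=GL_b(\C((\varepsilon)))$. The eigenvalues of $\zeta$ have $\varepsilon$-adic valuation $r$, and their leading coefficients do not depend on $\pi'$.

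For $\mu\in\R^b$, give $\varepsilon^m$ times the $i$th basis vector the degree $m+\mu_i$. This defines a decreasing filtration $\mathcal{F}_\mu$ by lattices. Let $\fg_{\mu,\rho}$ be the space of homogeneous matrices of degree $\rho$, and define $\fg_{\mu,\geq\rho}$ and $\fg_{\mu,>\rho}$ accordingly. Let $G_\mu$ and $L_\mu$ be the groups of units of $\fg_{\mu,\geq0}$ and $\fg_{\mu,0}$. The points of $G/G_\mu$ are the filtrations $g\mathcal{F}_\mu$. For $0\leq\rho\leq r$ and an $L_\mu$-orbit $\bO\subset\fg_{\mu,\rho}$, put
$$
X(\mu,\rho,\bO)=\{(\pi',gG_\mu)\in B\times G/G_\mu:\ g^{-1}\zeta g\in\bO+\fg_{\mu,>\rho}\}.
$$
If this is nonempty, the characteristic polynomial on $\bO$ is prescribed, and $\bO$ is nilpotent when $\rho<r$. The space $\fg_{\mu,\rho}$ is a representation space of a disjoint union of cyclic and linear quivers. So only finitely many orbits occur for each $(\mu,\rho)$.

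\begin{Lemma}\label{descent}
If all the families $X(\mu,r,\bO)$ are good, then all the families $X(\mu,\rho,\bO)$ are good.
\end{Lemma}
\begin{proof}
The hyperplanes $\mu_i-\mu_j\in\mathbb{Z}$, $\mu_i-\mu_j-\rho\in\mathbb{Z}$ and $\rho=r$ cut $(\R^b/\R)\times[0,r]$ into bounded facets, finitely many up to translation by $\mathbb{Z}^b$. The maxima of $\rho$ on their closures form a finite set $\Omega$. By descending induction on $\Omega$, it suffices to treat $\rho<r$, assuming the result for all $\rho'\in\Omega$ with $\rho'>\rho$.

Choose $\phi\in\bO$ in Jordan normal form, and let $\lambda\in\mathbb{Z}^b$ be the diagonal element of an $\mathfrak{sl}_2$-triple through $\phi$. Let $P_\lambda\subset L_\mu$ be the parabolic subgroup defined by $\lambda$, with Levi factor $L'$. By the theory of $\mathfrak{sl}_2$-triples, $P_\lambda$ contains the stabilizer of $\phi$, and $P_\lambda\phi$ is the sum of $L'\phi$ and the part of $\fg_{\mu,\rho}$ of $\lambda$-weight greater than $2$. For small $\delta>0$, put
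$$
(\mu_1,\rho_1,\bO_1)=(\mu+\delta\lambda,\ \rho+2\delta,\ L'\phi).
$$
Then $G_{\mu_1}$ is the preimage of $P_\lambda$ in $G_\mu$, and $\bO_1+\fg_{\mu_1,>\rho_1}=P_\lambda\phi+\fg_{\mu,>\rho}$. Since $\bO=L_\mu\times^{P_\lambda}P_\lambda\phi$, we obtain
$$
X(\mu_1,\rho_1,\bO_1)\cong X(\mu,\rho,\bO).
$$

Let $(\mu',\rho')$ maximize the second coordinate on the closure of the facet of $(\mu_1,\rho_1)$. Then $\rho'\in\Omega$ and $\rho'>\rho$. The group $G_{\mu_1}$ is the preimage in $G_{\mu'}$ of a parabolic subgroup of $L_{\mu'}$, and
$$
\fg_{\mu',>\rho'}\subset\fg_{\mu_1,>\rho_1}\subset\fg_{\mu_1,\geq\rho_1}\subset\fg_{\mu',\geq\rho'}.
$$
So $X(\mu_1,\rho_1,\bO_1)$ maps to the finite union of the good families $X(\mu',\rho',\bO')$. Over each of them it is a fiber bundle, whose structure group is the stabilizer in $L_{\mu'}$ of a point of $\bO'$. This stabilizer is the group of units of a finite-dimensional algebra, so it is connected.
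\end{proof}

\begin{proof}[Proof of Proposition \ref{const}]
First let $\zeta=\xi$. A point of $X(\mu,r,\bO)$ is a filtration with $\pi'\mathcal{F}^u\subset\mathcal{F}^{u+1/a}$. Its members are among the $\Lambda_j$, and the inclusions are equalities because $\pi'^{\,a}\Lambda_j=\varpi\Lambda_j$. Thus $\mathcal{F}$ is the chain $(\Lambda_j)$ with equally spaced jumps. The induced graded operator does not depend on $\pi'\in B$. These families are constant, so all families for $\xi$ are good by Lemma \ref{descent}.

Now let $\zeta=\gamma$, and let $\mathcal{F}$ be a filtration with $\gamma\mathcal{F}^u\subset\mathcal{F}^{u+d+1/2}$. Then $(1+\xi)^2=t^{-2d-1}\gamma^2$ preserves $\mathcal{F}$. Since $\xi$ is topologically nilpotent, the binomial series shows that $(1+\xi)^{\pm1}$ preserve $\mathcal{F}$. It follows that $\varpi\mathcal{F}^u=\mathcal{F}^{u+1/2}$. Hence these filtrations are exactly the filtrations by $\cO_E$-lattices which are preserved by $\xi$, with the index rescaled by $2$.

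Moreover, $1+\mathrm{gr}\,\xi$ is the unipotent square root of $t^{-2d-1}(\mathrm{gr}\,\gamma)^2$. So the isomorphism class of $(\mathrm{gr}\,\mathcal{F},\mathrm{gr}\,\gamma)$ over $\C[t^{\pm1}]$ and that of $(\mathrm{gr}\,\mathcal{F},\mathrm{gr}\,\xi)$ over $\C[\varpi^{\pm1}]$ determine each other. Each nonempty family $X(\mu,r,\bO)$ for $\gamma$ is thus a family $X(\mu',0,\bO')$ for $\xi$, and is good. By Lemma \ref{descent}, the families $X(0,0,\bO)$ for $\gamma$ are good. They stratify $Y_B$.
\end{proof}

\subsection{}
Let $\fa\subset\C[x_j^{\pm1},y_j]$ be the ideal generated by all $x_j-1$ and $y_j$.

\begin{Proposition}\label{coinv}
The subspace $\sym(\fa\,\cN_{d,e})$ has codimension at most $2\beta(J_{d,e})$ in $\cN_{d,e}^{S_a}$.
\end{Proposition}
\begin{proof}
Write $\beta=\beta(J_{d,e})$. We are in the second situation of Section 4.3. The map $\sym\circ\res$ exhibits $\cN_{d,e}^{S_a}/\sym(\fa\,\cN_{d,e})$ as a quotient of
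$$
\overline{N}=N_e\Big/\Big(\sum_jy_jN_e+\sum_{g\in\widetilde W}(1-g)N_e\Big).
$$
The group $\widetilde W$ permutes the components of $\Gr$ transitively. So $\overline N$ is spanned by classes on $\Gr^0$.

For large $N$, let $Y$ be the part of $Y_N(\psi(\varpi^e\fn))$ over $\Gr^0$. Let $Y_i\subset Y$ be the locus $c_i=0$, and let $Y^\circ$ be the complement of $\bigcup_iY_i$. By Lemma \ref{weights} for the map $\bigsqcup_i Y_i\to\bigcup_i Y_i$, the image of $H^T_*(\bigcup_iY_i)$ in $N_e$ lies in $\sum_i\alpha_iN_{e,i}$. It vanishes in $\overline{N}$ by Lemma \ref{ops}. By the long exact sequence, the image of $H^T_*(Y)$ in $\overline N$ is a subquotient of the $\C[y]$-module $H^T_*(Y^\circ)$.

The scalars in $T$ act trivially on $Y^\circ$, and the quotient torus acts freely. So $H^T_*(Y^\circ)$ is the free $\C[y_1]$-module on the Borel--Moore homology of $Y^\circ/T$. The function $c_0\cdots c_{a-1}$ maps $Y^\circ/T$ to $\C^\times$, with fiber $Y_B$ over $1$. The substitution $\varpi\mapsto\tau\varpi$, applied to $L$ and $\xi$, preserves $Y^\circ$ and multiplies this function by $\tau^{ae+1}$. Hence the map is a fiber bundle. By Proposition \ref{const}, the rank of $H^T_*(Y^\circ)$ is at most $2\beta$.

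Every subquotient is thus generated by at most $2\beta$ elements over $\C[y_1]$. Since $y_1$ annihilates $\overline N$, the image of $H^T_*(Y)$ has dimension at most $2\beta$. These images increase with $N$ and exhaust $\overline N$.
\end{proof}

\section{Proof of Theorem \ref{main}}
\subsection{}
We use the classical construction of self-linked ideals from symmetric matrices, see \cite{Val}. Let $o$ be the point $(1,0)$ of the plane, with ideal $\fm=(x-1,y)$. We grade polynomials by their degree in $x-1$ and $y$.

Let $\mathcal{P}$ be the vector space of pairs $\sigma=(P,Q)$, where $P$ is a symmetric $k\times k$ matrix and $Q$ is a column of length $k$, both with entries polynomials of degree at most $n$. Let $\Sigma\subset\mathcal{P}$ be the subspace where all entries lie in $\fm^2$. Put
$$
p=\det P,\qquad q=Q^{\mathsf T}\adj(P)\,Q,\qquad I'_\sigma=(p,q).
$$
Let $I_\sigma\supset I'_\sigma$ be the ideal of maximal minors of $(P\,|\,Q)$. It is generated by $p$ and the entries of $\adj(P)Q$. Near a point where $P$ has corank one, we can diagonalize $P$ by a congruence so that only $P_{11}$ vanishes there. Then locally
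\begin{equation}\label{local}
I_\sigma=(P_{11},Q_1),\qquad I'_\sigma=(P_{11},Q_1^2).
\end{equation}
Both ideals vanish where the corank is larger. So they have the same zero set.

Let $\sigma_0\in\Sigma$ be a general pair with homogeneous quadratic entries. The condition $\mathrm{rank}(P\,|\,Q)<k$ has codimension two, so at $\sigma_0$ it holds only at $o$. The ideal $I'=I'_{\sigma_0}$ is a complete intersection of colength $2k(2k+2)=n$. By the Hilbert--Burch theorem, $I=I_{\sigma_0}$ has $k+1$ generators of degree $2k$, and its relations are generated in degree $2k+2$. Hence
\begin{equation}\label{mI}
\fm I=\fm^{2k+1},\qquad \dim\C[x,y]/I=k(2k+1)+k=a.
\end{equation}

Fix a small ball around $o$, on which $x\neq0$. For $\sigma$ in a small connected neighborhood $\cU\subset\mathcal{P}$ of $\sigma_0$, the two ideals define finite subschemes $Z_\sigma\subset Z'_\sigma$ of this ball. Both families are determinantal of the expected codimension, so they are Cohen--Macaulay and flat over $\cU$. We obtain a holomorphic map
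\begin{equation}\label{map}
\cU\to\Hilb^a\times\Hilb^n,\qquad\sigma\mapsto(Z_\sigma,Z'_\sigma).
\end{equation}
For $\sigma\in\Sigma\cap\cU$, both schemes are supported at $o$, because the length of $Z'_\sigma$ at $o$ is already $2k(2k+2)$.

\begin{Lemma}\label{rank}
The restriction of (\ref{map}) to $\Sigma$ has rank at least $\kappa$ at $\sigma_0$.
\end{Lemma}
\begin{proof}
The differential is graded. So we can add the ranks coming from the quadratic terms and from the higher terms.

\emph{Higher terms.} The tangent space to $\Hilb^n$ at $I'$ is $(\C[x,y]/I')^2$, with coordinates $(\delta p,\delta q)$. Let $I''$ be the ideal generated by the entries of $\adj(P)$, so that $I\subset\fm^2I''$. As the entries of $\delta P$ run over $\fm^3$, the variation $\delta p=\mathrm{tr}(\adj(P)\,\delta P)$ runs over $\fm^3I''\supset\fm I=\fm^{2k+1}$. If $\delta P=0$ and the entries of $\delta Q$ run over $\fm^3$, then $\delta p=0$, and $\delta q=2\,\delta Q^{\mathsf T}\adj(P)Q$ runs over $\fm^3I=\fm^{2k+3}$ modulo $I'$. The bound on the degrees of the entries is harmless, since $\fm^n\subset I'$.

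The Hilbert function of $\C[x,y]/I'$ is $j+1$ in degree $j<2k$. In degrees $2k$, $2k+1$, $2k+2$ it equals $2k$, $2k$, $2k-1$. So the rank is at least
$$
\big(n-(2k^2+3k)\big)+\big(n-(2k^2+7k-1)\big)=n-6k+1.
$$

\emph{Quadratic terms.} The homogeneous quadratic pairs form a space of dimension $3k(k+3)/2$. Call $P$ simple if $gP=Ph$, for constant matrices $g$ and $h$, forces $g=h$ to be scalar. This is an open condition. It holds when the three coefficient matrices of $P$ are the identity, a diagonal matrix with distinct entries, and a matrix without zero entries. We bound the fibers of $\sigma\mapsto I_\sigma$ on the open set where $P$ is simple and $I_\sigma$ has finite colength.

By uniqueness of minimal resolutions, a point in the fiber through $(P,Q)$ has the form
$$
(P'\,|\,Q')=g\,(P\,|\,Q)\,(h'\,|\,h''),\qquad g\in GL_k(\C),\quad (h'\,|\,h'')\in GL_{k+1}(\C),
$$
where $h''$ is a column. The column span of $h'$ depends on $k$ parameters. Fix it. Any two of the resulting matrices $P',P''$ then differ by constant row and column operations, so after a congruence $P''=g_1P'$. Symmetry gives $g_1P'=P'g_1^{\mathsf T}$, and hence $g_1$ is scalar. Thus $P'$ lies in a single congruence class, of dimension at most $k^2$. Given $P'$, the pair $(g,h')$ is unique up to a scalar, and $Q'$ depends on at most $k+1$ further parameters.

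The fibers therefore have dimension at most $(k+1)^2$. Since $\sigma_0$ is general, the rank is at least
$$
\frac{3k(k+3)}{2}-(k+1)^2=\frac{k^2+5k-2}{2}.
$$
The two lower bounds add up to $\kappa$.
\end{proof}

\subsection{}
Let $\mathcal{D}\subset\cU$ be the locus where $Z_\sigma$ is not reduced. Let $\mathcal{D}'\subset\cU$ be the locus where $y$ does not generate the algebra of functions on $Z'_\sigma$.

\begin{Lemma}\label{codim}
The cycle of $Z'_\sigma$ is twice the cycle of $Z_\sigma$. The sets $\mathcal{D}$ and $\mathcal{D}'$ are proper analytic subsets of $\cU$, and $\mathcal{D}\cap\mathcal{D}'$ has codimension at least two.
\end{Lemma}
\begin{proof}
The $1$-jet of $\sigma$ at a given point of the plane is arbitrary. We count conditions on this jet and then subtract $2$ for the choice of the point. The loci where $P$ has corank $1$, $2$ and at least $3$ have codimensions $1$, $3$ and $6$.

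By (\ref{local}), a general $\sigma$ gives a reduced scheme $Z_\sigma$, and $Z'_\sigma$ has length two at each of its points. So $\mathcal{D}$ is proper, and the statement on cycles follows by continuity.

The scheme $Z'_\sigma$ fails to be curvilinear at a point only if $p$, $q$, $dp$ and $dq$ vanish there. In corank one, this imposes the four conditions $P_{11}=Q_1=0$, $dP_{11}=0$. On the irreducible locus of corank two, $dq=0$ is a nontrivial condition. So $Z'_\sigma$ is curvilinear outside a subset of codimension at least two in $\cU$.

The functions on a finite curvilinear scheme are generated by $y+\delta(x-1)$ for all but finitely many $\delta$. The shears $y\mapsto y+\delta(x-1)$ act on $\mathcal{P}$. Hence small shears move any $\sigma$ with curvilinear $Z'_\sigma$ out of $\mathcal{D}'$, and $\mathcal{D}'$ is proper. Small shears also preserve $\mathcal{D}$ locally, so $\mathcal{D}'$ contains no hypersurface component of $\mathcal{D}$.
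\end{proof}

Choose monomial bases $D_0$ of $\C[x,y]/I$ and $D'_0$ of $\C[x,y]/I'$, and shrink $\cU$ so that they remain bases on $\cU$. Let
$$
\lambda=\frac{\Delta}{\Delta_{D_0}}(Z_\sigma),\qquad \lambda'=\frac{\Delta}{\Delta_{D'_0}}(Z'_\sigma).
$$
These are nonzero holomorphic functions on $\cU$. Outside $\mathcal{D}\cup\mathcal{D}'$, the scheme $Z'_\sigma$ has the form (\ref{doubled}) with distinct $y_j$. So every $f\in\cN_{d,e}^{S_a}$ defines a holomorphic function there.

\begin{Lemma}\label{regular}
For $f\in\cN^{S_a}_{d,e}$, the function $\iota_e(f)=f\,\lambda'^{\,d+1}\lambda^{e+2}$ extends holomorphically to $\cU$.
\end{Lemma}
\begin{proof}
Outside $\mathcal{D}'$, the scheme $Z'_\sigma$ has the form (\ref{doubled}), and $f$ is a regular function on $\mathcal{C}'$. So $f$ is locally bounded there and extends.

Near a point outside $\mathcal{D}$, the scheme $Z'_\sigma$ consists of distinct points $(x_j,y_j)$ with nonzero tangent vectors $(\dot x_j,\dot y_j)$, all holomorphic in $\sigma$. We have $v_j=\dot x_j/\dot y_j$. Up to units,
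$$
\lambda=\prod_{i<j}(y_i-y_j),\qquad \lambda'=\prod_j\dot y_j\prod_{i<j}(y_i-y_j)^4,
$$
by the formula for the confluent Vandermonde determinant. So $\iota_e(f)$ is holomorphic there, by Proposition \ref{upper}. It extends across $\mathcal{D}\cap\mathcal{D}'$ by Lemma \ref{codim} and Hartogs' theorem.
\end{proof}

\subsection{Conclusion of the proof}
Let $\mathcal{R}$ be the ring of holomorphic germs at $\sigma_0\in\mathcal{P}$, and let $\mathcal{I}\subset\mathcal{R}$ be the ideal of $\Sigma$. Define $C_0$ to be the order of vanishing of $\lambda'\lambda^2$ along $\Sigma$. Take $d=m$, and let $\mathcal{Q}_m$ be the image of $\iota_m(\cN_{m,m}^{S_a})$ in $\mathcal{R}/\mathcal{I}^{C_0+1}$. We estimate its dimension in two ways.

By Proposition \ref{lower}, the space $\iota_m(\cN_{m,m}^{S_a})$ contains $\lambda'\lambda^2$ times every polynomial of degree at most $m$ in the Pl\"ucker ratios of $Z_\sigma$ and $Z'_\sigma$. By Lemma \ref{rank}, there are $\kappa$ ratios whose restrictions to $\Sigma$ are algebraically independent. The associated graded ring of $\mathcal{I}$ is a domain, so
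\begin{equation}\label{big}
\dim\mathcal{Q}_m\geq\binom{m+\kappa}{\kappa}.
\end{equation}

For the upper bound, apply Theorem \ref{haiman} to $I$. Let $(h_{ij})$ be the inverse of the matrix given there. The $g_i$ form a basis of $K$ over $K^{S_a}$, and every $f\in K$ satisfies
$$
f=\sum_{i,j}g_i\,h_{ij}\,\frac{\alt(g_jf)}{\Delta_{D_0}}.
$$
Let $f\in\cN_{m,e}$, and let $\nu$ be one of the $2a$ generators of $\fa$. Multiplying by $\nu$ and symmetrizing, we obtain
\begin{equation}\label{step}
\iota_e\big(\sym(\nu f)\big)=\sum_j\vartheta_{\nu,j}\ \iota_{e+1}\Big(\frac{\alt(g_jf)}{\Delta}\Big),\qquad \vartheta_{\nu,j}=\sum_ih_{ij}\sym(\nu g_i).
\end{equation}
The arguments of $\iota_{e+1}$ lie in $\cN_{m,e+1}^{S_a}$ by (\ref{raise}). The germs $\vartheta_{\nu,j}$ lie in $\mathcal{I}$, because the $h_{ij}$ are regular at $I$ and $Z_\sigma$ is supported at $o$ for $\sigma\in\Sigma$. They span a finite-dimensional space $\mathcal{V}\subset\mathcal{I}$, which does not depend on $m$ or $e$.

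By Proposition \ref{coinv}, Lemma \ref{regular} and (\ref{step}), there are subspaces $\mathcal{S}_e\subset\mathcal{R}$ with
$$
\iota_e(\cN_{m,e}^{S_a})\subset\mathcal{S}_e+\mathcal{V}\cdot\iota_{e+1}(\cN_{m,e+1}^{S_a}),\qquad\dim\mathcal{S}_e\leq2\beta(J_{m,e}).
$$
Apply this for $e=m,\dots,m+C_0$ in turn. By Lemma \ref{regular}, the last remainder lies in $\mathcal{I}^{C_0+1}$. Therefore
$$
\dim\mathcal{Q}_m\leq2\sum_{i=0}^{C_0}(\dim\mathcal{V})^i\,\beta(J_{m,m+i}).
$$
Together with (\ref{big}), this proves Theorem \ref{main}. \qed

\begin{Note}
For $e=0$, the varieties $J_{d,0}$ are paved by affine spaces \cite{GMO}. Our argument needs both $d$ and $e$ to grow, since it uses the Pl\"ucker ratios of both schemes. The punctual Hilbert scheme of $n$ points alone has dimension $n-1$, which is the exponent in Proposition \ref{euler}.
\end{Note}

\end{document}
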